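# A non-ergodic area-preserving C¹ Anosov diffeomorphism, and the critical modulus for ergodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Anosov's ergodicity theorem fails in class $C^1$. Consider area-preserving Anosov diffeomorphisms of the two-torus whose derivative has modulus of continuity $(\log 1/r)^{-\gamma}$. If $\gamma>1/2$, all of them are ergodic. If $\gamma<1/2$, the non-ergodic ones are $C^1$-dense.

## 1. Results

Put $\omega_\gamma(r)=(\log(e+1/r))^{-\gamma}$. Let $\mathcal C_\gamma$ be the class of $C^1$ diffeomorphisms of $\mathbb T^2$ such that $|Df(p)-Df(q)|\le C\omega_\gamma(|p-q|)$ for some $C$.

**Previous results.** Anosov [An] proved that $C^2$ volume-preserving Anosov diffeomorphisms are ergodic. The distortion estimates behind his proof persist when the derivative is Dini continuous (see [DGT] and its references), which here means $\gamma>1$.

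Whether $C^1$ suffices is a long-standing question, and I know of no earlier answer in any dimension. The closest results are the following.

- Bowen [Bo] constructed a $C^1$ horseshoe of positive area. Robinson and Young [RY] constructed a $C^1$ Anosov diffeomorphism with non-absolutely-continuous foliations. These examples do not preserve area.
- Quas [Q], building on Bramson and Kalikow [BK], constructed a non-ergodic Lebesgue-preserving $C^1$ expanding circle map.
- For symbolic $g$-measures, square-summable variations imply uniqueness [JO], and the exponent 2 is sharp [BHS].

We answer the question and find the critical exponent.

**Theorem A.** *Let $0<\gamma<1/2$, and let $f_0$ be a $C^2$ area-preserving Anosov diffeomorphism of $\mathbb T^2$. Every $C^1$ neighbourhood of $f_0$ contains an area-preserving Anosov diffeomorphism in $\mathcal C_\gamma$ that is not ergodic.*

**Theorem B.** *If $\gamma>1/2$, every area-preserving Anosov diffeomorphism in $\mathcal C_\gamma$ is ergodic.*

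Smooth maps are $C^1$-dense among conservative diffeomorphisms [Av]. Hence non-ergodicity is dense among $C^1$ area-preserving Anosov diffeomorphisms of $\mathbb T^2$. Products give non-ergodic examples on $\mathbb T^d$ for every $d\ge4$. The endpoint $\gamma=1/2$ is not decided here.

**Method.** We seek a sharp modulus threshold, as Tong and Li [TL] do for planar $C^1$ linearization. In both settings, distortion along an orbit is a sum of contributions from geometrically decreasing scales, and bumps planted at those scales prescribe the terms of the sum. For their saddles, as for Livšic's theorem [JZ], the threshold is the Dini condition. Area preservation turns the sums into martingales, which moves the threshold to $1/2$. We choose the bumps by a minimax argument.

We freely use stable manifolds, local product structure and structural stability. For $C^2$ Anosov maps of $\mathbb T^2$ we also use bounded distortion, Lipschitz holonomies, and Markov partitions bounded by stable and unstable arcs. See [KH, AW].

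## 2. The geometry of small rectangles

Let $f\in\mathcal C_\gamma$ be an area-preserving Anosov diffeomorphism. Let $\lambda>1$ be a lower bound for its hyperbolicity rates, and let $\Lambda$ be a Lipschitz constant for $f^{\pm1}$. All estimates in this section are uniform over $C^1$-compact families with a common modulus.

We write $|Q|$ for Lebesgue measure and $U(z,r)$ for a ball. We put $\delta(N)=N^{-2\gamma}\log^C N$, with $C$ a large constant.

### Packed families

An indexed family of sets $Q$ in dimension $d\in\{1,2\}$ is *packed* if:

- $|Q|\asymp(\operatorname{diam}Q)^d$;
- for each $r$, almost every point lies in $O(1)$ members with diameter in $[r,2r]$.

For such a family and weights $x_Q\ge0$, Vitali's covering lemma gives
$$\sum_{Q\subset U}x_Q\le A|U|\ \text{ for all balls }U\quad\Longrightarrow\quad\sum_Q x_Q\lesssim A\,\Big|\bigcup Q\Big|.\tag{1}$$

**Lemma 1.** *Given a packed family, let $g_Q=O(1)$ have mean zero and be supported within $O(\operatorname{diam}Q)$ of $Q$. Assume $\|g_Q(\cdot+h)-g_Q\|_2^2\lesssim |h||Q|/\operatorname{diam}Q$. Then*
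$$\Big\|\sum c_Qg_Q\Big\|_2^2\lesssim\sum c_Q^2|Q|,\qquad \sum\frac{|\langle F,g_Q\rangle|^2}{|Q|}\lesssim\|F\|_2^2 .$$

*Proof.* Let $F_n$ and $A_n^2$ be the parts of $\sum c_Qg_Q$ and $\sum c_Q^2|Q|$ with diameter about $2^{-n}$. By a volume count, the supports at one scale have bounded overlap. So $\|F_n(\cdot+h)-F_n\|_2\lesssim(2^n|h|)^{1/2}A_n$.

For $n'\ge n$, subtract from $F_n$ its mean near the support of each term of $F_{n'}$. This gives $|\langle F_n,F_{n'}\rangle|\lesssim2^{(n-n')/2}A_nA_{n'}$. Summing proves the first inequality. The second is its dual. ∎

### Roughness

Define
$$\beta_n(z)=2^n\sum_{F=f,f^{-1}}\ \inf_{A\text{ affine}}\ \sup_{U(z,2^{-n})}|F-A|,$$
$$\varrho_n(z)=n^{-3}+\sum_{|s|\le K\log n}\ \sum_{0\le k\le K\log n}\beta_{n-k}(f^sz),$$
where $K$ is a large constant. Since $\beta_n\lesssim n^{-\gamma}$, we have $\varrho_n\to0$ uniformly. Part (b) below is a version of Dorronsoro's estimate [Do].

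**Lemma 2.** *Let $n$ and $N$ be large.*

*(a) For each $z$ there are directions $e^s,e^u$, within $o(1)$ of $E^s(z),E^u(z)$, with the following property. Two points of $U(z,2^{-n})$ on one local stable leaf differ by a multiple of $e^s$ plus $O(\varrho_n(z)2^{-n})$. The same holds for unstable leaves and $e^u$.*

*(b) If $U$ is a ball of radius $\gtrsim2^{-N}$, then $\sum_{N\le n<2N}\int_U\varrho_n^2\lesssim\delta(N)|U|$.*

*Proof.* (a) Choose $S\asymp\log n$ with $\lambda^{-S}\le n^{-3}$. Let $J_s$ be the unstable expansion of $Df^s(z)$ in an adapted norm. Since $(1+Cn^{-\gamma})^S\le2$, for $s\le S$ the set $f^sU(z,2^{-n})$ lies in a ball about $f^sz$ of dyadic radius $r_s\asymp J_s2^{-n}$.

Let $L_s=Df(f^sz)+O(n^{-\gamma})$ be the linear part of the best affine approximation of $f$ on that ball. Take a covector $\pi_S$ annihilating $E^s(f^Sz)$, set $\pi_s=\pi_{s+1}L_s$, and normalize by $|\pi_0|=1$. By backward induction, the stable component of $\pi_s$ is $O(n^{-\gamma})$ times its unstable component, and $|\pi_s|\asymp J_s^{-1}$.

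For $p,q$ as in the statement, put $v_s=f^sp-f^sq$. Then
$$\pi_0v_0=\pi_Sv_S-\sum_{s<S}\pi_{s+1}(v_{s+1}-L_sv_s).$$
The first term is $O(n^{-3}2^{-n})$. The $s$-th summand is $O(2^{-n})$ times the $\beta$-number of $U(f^sz,r_s)$. So $e^s=\ker\pi_0$ works. Apply the same argument to $f^{-1}$ to obtain $e^u$.

(b) By Cauchy–Schwarz and invariance of area, it suffices to bound $\sum_n\int_{f^sU}\beta_n^2$, where $|s|\lesssim\log N$ and $N-O(\log N)\le n<2N$.

The map $f^s$ is $N^{O(1)}$-bi-Lipschitz. So $f^sU$ is covered by balls $U'$ of radius $2^{-N'}$, with $N'=N+O(\log N)$, of total area $\lesssim|U|$. On each $U'$, the $O(\log N)$ terms with $n\le N'$ contribute $O(N^{-2\gamma}|U'|)$ each.

For $n>N'$, subtract from $F=f^{\pm1}$ its affine Taylor polynomial at the centre of $U'$. Multiply by a cutoff that equals 1 on $2U'$ and is supported in $3U'$. The resulting function $v$ has $\|Dv\|_\infty\lesssim N^{-\gamma}$. By the Sobolev and Bernstein inequalities, its Littlewood–Paley pieces $v_j$ satisfy
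$$\Big\|\sup_{U(\cdot,2^{-j})}|D^kv_j|\Big\|_2\lesssim2^{(k-1)j}\|Dv_j\|_2 .$$

For $j\le n$, use this with $k=2$ and Taylor's formula. For $n<j\le n+3\log_2N$, use $k=0$ and cover a ball of radius $2^{-n}$ by $O(4^{j-n})$ balls of radius $2^{-j}$. For larger $j$, use $\|v_j\|_\infty\lesssim2^{-j}$. Thus the contribution of $F$ to $\|\beta_n\|_{L^2(U')}$ is
$$\lesssim\sum_{j\le n+3\log_2N}\min(1,2^{j-n})\|Dv_j\|_2+N^{-3}|U'|^{1/2}.$$
By Young's inequality, the sum of the squares over $n$ is $O(N^{-2\gamma}\log^2N\,|U'|)$. ∎

### Squares

A *rectangle* is the local product of a short unstable arc and a short stable arc, or an iterate of such a set. Its unstable arcs are its *plaques*. A *slice* is a subrectangle made of whole plaques. A *strip* is a subrectangle made of whole stable arcs. A *square* is a small rectangle with comparable side lengths.

The line fields $E^s,E^u$ are continuous, so a square is nearly a parallelogram. For small $r$, a rectangle of area $\asymp r^2$ with one plaque of length $\asymp r$ is therefore a square.

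Under iteration, the ratio of the sides through a corner runs from $0$ to $\infty$ with bounded multiplicative steps. So each small rectangle $R$ has a *square time* $s$, at which $f^sR$ is a square of diameter $\lesssim\lambda^{-|s|}\operatorname{diam}R$.

For a square $Q$, choose $n(Q)$ so that $2^{-n(Q)}$ is comparable to a large fixed multiple of $\operatorname{diam}Q$. Put $\varrho(Q)=\min_Q\varrho_{n(Q)}$. Lemma 2(a) provides affine *model coordinates* $(u,v)$ near $Q$ in which, up to $O(\varrho(Q))$:

- $Q$ is $[0,1]^2$;
- $u$ is constant on stable arcs;
- $v$ is constant on unstable arcs.

In particular:

(H) *If $Q$ is cut into two slices of equal area, the area fractions of a strip in the two slices differ by $O(\varrho(Q))$. Up to $o(1)$, they equal its length fraction in any plaque.*

Lemma 2(b) and (1) show that a packed family of squares with all $n(Q)\ge N$ satisfies
$$\sum\varrho(Q)^2|Q|\lesssim\delta(N)\Big|\bigcup Q\Big|.\tag{2}$$

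## 3. Proof of Theorem B

Suppose $E$ is invariant and $0<|E|<1$. The first step of Hopf's argument needs no absolute continuity. It shows that $E$ agrees almost everywhere with a union of stable leaves, and also with a union of unstable leaves.

By the density theorem, continuity and connectedness, there are squares $R$ of arbitrarily small diameter $r$ in which $E$ has density exactly $1/2$. Give $R$ its normalized area $\mathbb P$. Let $\mathbf u$ and $\mathbf s$ be the plaque and the stable arc through a random point. Their joint law has total variation distance at least $1/4$ from the product of their laws. We show that this distance tends to $0$ with $r$.

**Cells.** Bisect $R$ repeatedly into strips of equal area. Then bisect each strip of generation $j$ repeatedly into slices of equal area. After $i$ steps, call the slices $(j,i)$-*cells*.

Let $g_{j,i}$ be the conditional probability, given the $(j,i)$-cell, of the left half of the generation-$j$ strip. This is a martingale in $i$ starting at $1/2$. Its limit $g_j$ is the conditional probability given $\mathbf u$ and the strip.

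Call a $(j,i)$-cell *alive* if it contains a point at which $|g_{j',i'}-\frac12|\le\frac18$ for all $(j',i')\le(j,i)$ in lexicographic order. Assign a square time to each cell.

*Claim.* For fixed $s$, the squares $f^sQ$, with $Q$ alive and of square time $s$, are packed.

Suppose cells $Q,Q'$ of types $(j,i),(j',i')$ overlap, with $j'\le j$, and both images have diameter $\asymp\rho$. Let $z\in Q$ witness that $Q$ is alive. For $j'\le k\le j$, let $w_k$ be the length of the $f^s$-image of the plaque of $z$ in its generation-$k$ strip. Then $w_{j'}\asymp w_j\asymp\rho$.

The cell of generation $k$ that contains $z$ and has area $|Q|$ is therefore a square at time $s$. By (H), $w_{k+1}/w_k\le\frac58+o(1)$ for $k<j$. Hence $j-j'=O(1)$, and comparing areas gives $i-i'=O(1)$. This proves the claim.

**Summation.** Let $M_j$ be the martingale obtained from $g_{j,i}-\frac12$ by keeping only the increments made on alive cells. By (H), (2) and Doob's inequality,
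$$\eta:=\sum_j\mathbb E\sup_i|M_{j,i}|^2\lesssim\sum_{s\in\mathbb Z}\delta\big(\log(1/r)+|s|\big).$$
This tends to $0$ with $r$, because $2\gamma>1$.

If a point ever violates $|g_{j,i}-\frac12|\le\frac18$, then $|M_{j,i}|>\frac18$ at its first violation. At every other point, $g_j-\frac12=M_{j,\infty}$ for all $j$. So, with probability $1-O(\sqrt\eta)$,
$$\sum_j(g_j-\tfrac12)^2\le\sqrt\eta .$$

We finish with a likelihood-ratio argument, as in [JO]. Replace $g_j$ by $\frac12$ from the first index at which the partial sum exceeds $\sqrt\eta$. This changes the joint law of $\mathbf u$ and the binary digits of $\mathbf s$ by $O(\sqrt\eta)$ in total variation.

On $\mathbf u$ and any finite number of digits, the new law has density $\prod(1\pm2x_j)$ with respect to the product law. Here the $x_j$ are predictable and $\sum x_j^2\le\sqrt\eta$. The density has second moment at most $e^{4\sqrt\eta}$, so it tends to 1 in $L^1$, uniformly in the number of digits. This is the desired contradiction. ∎

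## 4. Theorem A: the setting

We may assume $1/4<\gamma<1/2$. Fix $\alpha\in(\gamma,1/2)$.

The plan is as follows. To each perturbation $X$ of $f_0$ we attach an almost invariant, almost $\{0,1\}$-valued function $\theta$. We need to prevent $\theta$ from oscillating on finer and finer scales as its invariance improves. To do so we define a linear functional $\mathcal L_X$ on perturbations. It nearly vanishes at $X$ itself (§5), but it is large at some admissible perturbation if $\theta$ oscillates (§6). A minimax theorem supplies an $X$ that maximizes its own functional (§7).

Parameters are chosen in this order: a small $\kappa$, a rectangle $B$, a small $\varepsilon$, a large $t_0$, and finally $m\to\infty$. **Implied constants do not depend on these parameters unless indicated.**

### The maps

Let $\mathcal K$ be the set of divergence-free vector fields $X$ on $\mathbb T^2$ with
$$\|X\|_{C^1}\le\varepsilon,\qquad|DX(p)-DX(q)|\le\varepsilon\,\omega_\gamma(|p-q|).$$
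It is convex and $C^1$-compact. Put
$$P=(\mathrm{id}-X)^{-1},\qquad\Phi=(\mathrm{id}+X)\circ P=2P-\mathrm{id},\qquad f=f_X=\Phi^{-1}\circ f_0 .$$
Since $DX$ has trace zero, $\det(I+DX)=\det(I-DX)$. So $f$ preserves area. It is Anosov, belongs to $\mathcal C_\gamma$, and is $O(\varepsilon)$-close to $f_0$ in $C^1$.

### The box

**Lemma 3.** *There is $c_0>0$ with the following property. For every $\kappa\in(0,c_0)$ there are a small $f_0$-rectangle $B$ with stable sides $e_0,e_2$, a stable arc $e_1$ cutting it into strips $B^1\supset e_0$ and $B^2$, and a finite family $\mathcal V$ of strips of $B$, such that:*

1. *For $s\ge1$, $\operatorname{int}B$ misses $f_0^s(e_0\cup e_1\cup e_2)$ and the $f_0^{-s}$-images of the unstable sides of $B$.*
2. *For $s\ge1$, each component of $\operatorname{int}B\cap f_0^{-s}\operatorname{int}B$ lies in a member of $\mathcal V$.*
3. *In every slice of $B$, the area fraction of $B^1$ is in $[5c_0,1-5c_0]$, and that of each $V\in\mathcal V$ is at most $\kappa$.*

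*Proof.* Take a Markov partition with boundary $\partial^s\cup\partial^u$, and an element $R_0$ crossed by an arc $e$ of $f_0^{-1}\partial^s$. Let $B$ be one of the slices into which $f_0^k\partial^u$ cuts $f_0^{-k}R_0$, and let $e_1=B\cap f_0^{-k}e$. The Markov property gives 1. Bounded distortion gives the bound for $B^1$, with $c_0$ independent of $k$.

As $k\to\infty$, these slices shrink and their union becomes dense. Given $s_0$, we can thus choose $B$ near a non-periodic point so that $B\cap f_0^{-s}B=\emptyset$ for $1\le s\le s_0$. The components in 2 are then strips of relative width $O(\lambda^{-s_0})$. Take $s_0$ large, and let $\mathcal V$ consist of overlapping strips whose relative width is a small multiple of $\kappa$. ∎

Let $A_0$ be the area of this box. Transport all these sets to $f=f_X$ by the conjugacy, keeping their names. For small $\varepsilon$ we have $|B|\ge A_0/2$. Properties 1 and 2 persist, and 1 implies *nesting*:

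(N) *For $s>t$, the arcs $f^{-t}e_j$ miss $\operatorname{int}f^{-s}B$. Each component of $\operatorname{int}f^{-s}B\cap\operatorname{int}f^{-t}B$ is a slice of $f^{-s}B$, and a strip of $f^{-t}B^1$ or of $f^{-t}B^2$.*

### Ratios

Let $\mathbf p=(p_0,p_1,p_2,p_3)$ be points with $p_2-p_0$ and $p_3-p_1$ independent. Define a covector $\pi_{\mathbf p}$ and numbers $G=G(\mathbf p)$ and $k=k(\mathbf p)$ by
$$\pi_{\mathbf p}(p_2-p_0)=1,\qquad\pi_{\mathbf p}(p_3-p_1)=0,\qquad(1-G)p_0+Gp_2-p_1=k(p_3-p_1).$$
Thus $G=\pi_{\mathbf p}(p_1-p_0)$, and $G$ is an affine invariant. The operator
$$\Delta_{\mathbf p}Y=(1-G)Y(p_0)+GY(p_2)-Y(p_1)-k\big(Y(p_3)-Y(p_1)\big)$$
annihilates affine maps $Y$.

For $y\in B$ and large $t$, let $z_0,z_1,z_2$ be the points where the plaque of $f^{-t}y$ in $f^{-t}B$ meets $f^{-t}e_0,f^{-t}e_1,f^{-t}e_2$. Put $w_t(y)=|z_2-z_0|$. Then $\log(1/w_t)\asymp t$ once $t$ is large in terms of $B$.

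Mark an interior point of $e_1$, also transported by the conjugacy. Let $z_3\in f^{-t}e_1$ be at distance $w_t$ from $z_1$, in the direction of the preimage of the marked point. Put
$$\mathbf z=(z_0,\dots,z_3),\qquad G_t(y)=G(\mathbf z).$$
Up to $o(1)$, $G_t$ is the length fraction of $f^{-t}B^1$ in the plaque.

Call $t$ *active at $z$* if $f^tz\in\operatorname{int}B$ and $G_t(f^tz)\in[c_0,1-c_0]$. By (N):

(A) *From one active time at $z$ to the next, the width $w_t(f^tz)$ is multiplied by at most $1-c_0/2$.*

Put $\varrho^t(y)=\varrho_n(f^{-t}y)$, where $2^{-n}$ is comparable to a large fixed multiple of $w_t(y)$. By (A), each pair $(z,n)$ arises from $O(1)$ active times. Lemma 2(b) therefore gives
$$\sum_{N\le t<2N}\int_{\{c_0\le G_t\le1-c_0\}}(\varrho^t)^2\lesssim\delta(N).\tag{3}$$

### Good plaques

Label each plaque of $B$ by the area $\sigma\in[0,|B|]$ on one fixed side of it. Call a slice *regular* if the fraction of $B^1$ in it lies in $[4c_0,1-4c_0]$ and the fraction of each $V\in\mathcal V$ is at most $2\kappa$. Call $\sigma$ *good* if every dyadic slice of generation at least $i_0$ containing it is regular.

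**Lemma 4.** *For $i_0$ large and then $\varepsilon$ small, the good set has measure at least $\frac34|B|$ for every $X\in\mathcal K$.*

*Proof.* The fractions are dyadic martingales. Given $i_0$, for small $\varepsilon$ they are within $\kappa/2$ of their values for $f_0$ at generation $i_0$.

If a regular slice $R$ has square time $-t$, then $t$ is active throughout the interior of $f^{-t}R$. By (A), these squares are packed. Stop the martingales at the first irregular slice. By (H), (2) and Chebyshev's inequality, the set on which they stop has measure $\lesssim(1+\#\mathcal V)\kappa^{-2}\delta(i_0)$. This tends to $0$ as $i_0\to\infty$. ∎

### Almost invariant functions

**Lemma 5.** *For large $m$, put $M=\lceil\kappa A_0m\rceil$. There is a function $\theta=\theta_{X,m}:\mathbb T^2\to[0,1]$, depending continuously on $X$ in the uniform norm, such that*
$$\int\theta=\tfrac12,\qquad\|\theta\circ f-\theta\|_\infty\le\frac1M,\qquad\int\theta(1-\theta)\le\kappa A_0+O(1/m).$$
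*Its Lipschitz constant is at most $m^2\Lambda^{3m}$, and its oscillation on each plaque of $B$ is $O(m^2\lambda^{-m})$.*

*Proof.* Let $h_r(z)$ be $m^2(r-\operatorname{dist}(z,0))$, truncated to $[0,1]$. Put $\Theta=\max_{m\le j<2m}h_r\circ f^{-j}$. The integral $\int\Theta$ is continuous in $(r,X)$, and strictly increasing in $r$ while it lies in $(0,1)$. So a unique $r$, continuous in $X$, makes it $1/2$. The set $\{0<\Theta<1\}$ has area $O(1/m)$.

By invariance of area, the sequence $\int\max_{0\le j<k}h_r\circ f^{-j}$ is concave in $k$. It is bounded by 1. Its increment from $m$ to $m+1$ is $\frac12\|\Theta\circ f-\Theta\|_1$, which is therefore at most $1/m$.

Put $\theta=M^{-1}\sum_{0\le j<M}\Theta\circ f^{-j}$. Then $\|\theta-\Theta\|_1\le\kappa A_0$, and all the claims follow. ∎

## 5. The functional

For $y\in B$, with $\mathbf z$ as above, define a linear functional of vector fields $Y$ by
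$$\mathcal D_t[Y](y)=(\pi_{\mathbf z}+\pi_{\Phi\mathbf z})(\Delta_{P\mathbf z}Y).$$

**Lemma 6.** *We have $G_t-G_{t+1}=\mathcal D_t[X]+O\big((\varrho^t+\varrho^{t+1})^2\big)$ and $G_t-G_{t+1}=O(\varrho^t+\varrho^{t+1})$.*

*Proof.* Put $\mathbf p=P\mathbf z$, so that $\mathbf z=(\mathrm{id}-X)\mathbf p$ and $\Phi\mathbf z=(\mathrm{id}+X)\mathbf p$. Apply $\pi_{\mathbf z}$ and $\pi_{\Phi\mathbf z}$ to the identities $\Delta_{\mathbf p}(\mathrm{id}\mp X)=\mp\Delta_{\mathbf p}X$. This gives
$$G(\mathbf p)-G(\mathbf z)=-\pi_{\mathbf z}\Delta_{\mathbf p}X,\qquad G(\mathbf p)-G(\Phi\mathbf z)=\pi_{\Phi\mathbf z}\Delta_{\mathbf p}X.$$
Hence $G(\mathbf z)-G(\Phi\mathbf z)=\mathcal D_t[X]$ exactly.

Let $\mathbf q=f^{-1}\mathbf z=f_0^{-1}\Phi\mathbf z$. Since $f_0$ is $C^2$, $G(\mathbf q)=G(\Phi\mathbf z)+O(w_t)$, and $w_t\lesssim(\varrho^t)^2$. Affine approximation of $f^{-1}$ gives $G(\mathbf q)=G(\mathbf z)+O(\varrho^t)$.

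The quadruple $\mathbf q'$ defining $G_{t+1}$ differs from $\mathbf q$ only in its last point. So
$$G(\mathbf q)-G(\mathbf q')=k(\mathbf q)\,\pi_{\mathbf q'}(q_3-q_1).$$
Both factors are $O(\varrho^{t+1})$ by Lemma 2(a), applied to the unstable and the stable leaf respectively. ∎

Choose a smooth $\chi$, supported in $[2c_0,1-2c_0]$ and equal to 1 on $[3c_0,1-3c_0]$. Put $b=1_{B^1}$, $\Xi(G,b)=\chi(G)(b-G)$ and $\mu=-\partial_G\Xi$.

Let $m\ge t_0$ and $T=C_1m$, where $C_1$ is a large constant. Let $a_t=t^\alpha$ on $[t_0,T]$, let $a_t=0$ outside $(t_0/2,2T)$, and interpolate linearly. Then $|a_t-a_{t-1}|\lesssim t^{\alpha-1}$. Define
$$\mathcal L_X(Y)=\sum_ta_t\int_B\theta\,\mu(G_t,b)\,\mathcal D_t[Y].$$
This finite sum is linear in $Y$. It is jointly continuous on $\mathcal K\times\mathcal K$, by continuity of the conjugacy and dominated convergence.

In the rest of §5 and in §6, $o(1)$ means a quantity tending to $0$ as $t_0\to\infty$, uniformly in $X$ and $m$, with $\kappa,B,\varepsilon$ fixed.

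**Proposition 7.** $\mathcal L_X(X)=o(1)$.

*Proof.* Put $\xi_t=1_B\,\Xi(G_t,b)$ and $d_t=a_t-a_{t-1}$. By Lemma 6,
$$\xi_{t+1}-\xi_t=\mu(G_t,b)\mathcal D_t[X]+O\big((\varrho^t+\varrho^{t+1})^2\big).$$
The error vanishes unless both $G_t$ and $G_{t+1}$ lie in $[c_0,1-c_0]$. Using (3), the inequality $\alpha<2\gamma$, and summation by parts, we get
$$\mathcal L_X(X)=-\sum_td_t\langle\theta\circ f^t,\xi_t\circ f^t\rangle+o(1).\tag{4}$$

We now replace the functions $\xi_t\circ f^t$ by orthogonal ones. Fix a smooth foliation uniformly transverse to the stable directions. A *$t$-crossing* is an arc of this foliation in $f^{-t}B$ that joins its two stable sides. The $t$-crossings fill $f^{-t}B$, except for a set of exponentially small area at its two ends.

Each crossing carries a smooth conditional probability induced by area. Let $G^\flat$ be the conditional probability of $f^{-t}B^1$. Put $\eta_t=\Xi(G^\flat,b\circ f^t)$ on the $t$-crossings and $\eta_t=0$ elsewhere.

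The function $\eta_s$ has mean zero on each $s$-crossing. For $t<s$, $\eta_t$ is constant on each $s$-crossing, by (N). So the $\eta_t$ are bounded and pairwise orthogonal.

By Lemma 2(a), $G^\flat=G_t\circ f^t+O(\varrho^t\circ f^t)$. By (3) and Cauchy–Schwarz, replacing $\xi_t\circ f^t$ by $\eta_t$ in (4) costs $O(N^{\alpha-1/2}\delta(N)^{1/2})$ on the block $N\le t<2N$. The total cost is $o(1)$.

Finally, write $\theta\circ f^t=\theta+\sum_{s<t}(\theta\circ f^{s+1}-\theta\circ f^s)$. Each increment is bounded by $1/M$, so orthogonality gives
$$\Big|\sum_td_t\langle\theta\circ f^t,\eta_t\rangle\Big|\lesssim\Big(1+\frac{2T}M\Big)\Big(\sum_td_t^2\Big)^{1/2}\lesssim\frac{t_0^{\alpha-1/2}}{\kappa A_0}=o(1).\qquad∎$$

## 6. The functional detects oscillation

Take a compactly supported $C^3$ orthonormal wavelet basis of $L^2(\mathbb R)$ [Da]. Write its elements as $|I|^{-1/2}\psi_I$. Here $I$ runs over fixed dilates of the dyadic intervals, and $\psi_I$ is the affine copy on $I$ of a mean-zero function $\psi$ on $[0,1]$ supported in $[\frac13,\frac23]$.

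Let $\bar\theta(\sigma)$ be the conditional mean of $\theta$ on the plaque $\sigma$, extended by zero to $\mathbb R$. Put $c_I=|I|^{-1}\int\bar\theta\psi_I$. Then $|c_I|\lesssim1$ and $\sum c_I^2|I|\le|B|$.

Let $\mathcal I$ be the set of those $I\subset[0,|B|]$ that contain a good value and satisfy $\Lambda^{-7m}\le|I|\le\Lambda^{-3t_0}$.

**Proposition 8.** *For large $t_0$ and every $X\in\mathcal K$,*
$$\sum_{I\in\mathcal I}c_I^2|I|\le\max_{Y\in\mathcal K}\mathcal L_X(Y)+O(\kappa|B|)+o(1).$$

*Proof.* We construct one bump for each $I$, evaluate $\mathcal L_X$ on it, and add up most of the bumps.

### Step 1: the bumps

For $I\in\mathcal I$, let $R_I$ be the corresponding slice of $B$. Choose $t=t(I)$ so that $Q=Q_I=f^{-t}R_I$ is a square whose width is at most $1/100$ of its height. Then $|Q|=|I|$ and $t\asymp n(Q)$. Also $t_0\le t\le T$, provided $C_1$ is large.

Apply (H) to a dyadic slice of comparable area that contains the good plaque. It shows that $G_t\circ f^t\in[4c_0-o(1),1-4c_0+o(1)]$ on $Q$. It also shows that each component of $Q\cap f^{-s}B$ with $s>t$ has relative width $O(\kappa)$. By (A), the family $(Q_I)$ is packed.

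Fix $I$. Write $r=\operatorname{diam}Q$, $n=n(Q)$ and $\varrho=\varrho(Q)$. Orient the model coordinates so that $u$ increases from $f^{-t}e_0$ to $f^{-t}e_2$, and $v$ increases with $\sigma$. On $Q$,
$$\psi_I(\sigma\circ f^t)=\psi(v)+O(\varrho).\tag{5}$$

Near $Q$, the map $\Phi=f_0\circ f^{-1}$ is within $O(\varrho r)$ of an affine map $\Phi_*$. Its linear part $L$ is close to the identity. Area preservation gives $\det L=1+O(\varrho)$, so $L+L^{-1}=(\operatorname{tr}L)\,\mathrm{Id}+O(\varrho)$. Put
$$P_*=\tfrac12(\mathrm{id}+\Phi_*),\qquad(\hat u,\hat v)=(u,v)\circ P_*^{-1},\qquad c_*=1+\tfrac12\operatorname{tr}L .$$

Fix $\phi\in C_c^\infty(0,1)$ equal to 1 on $[c_0,1-c_0]$. Let $\Psi$ be the compactly supported primitive of $\psi$. Define
$$Y_I=-c_*^{-1}\big(\phi(\hat u)\psi(\hat v)\,\partial_{\hat u}-\phi'(\hat u)\Psi(\hat v)\,\partial_{\hat v}\big).$$
This field is divergence-free and supported in $P(\operatorname{int}Q\cap\{0.3<v<0.7\})$. It satisfies $\|D^kY_I\|_\infty\lesssim r^{1-k}$ for $k\le2$.

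### Step 2: evaluation

Put $E_I=\mathcal L_X(Y_I)/(a_t|I|)-c_I$. We claim that
$$\sum_{I\in\mathcal I}E_I^2|I|\lesssim\kappa^2|B|+o(1).\tag{6}$$

*Which plaques contribute.* If $\mathcal D_s[Y_I]\ne0$, one of the four points $z_j$ lies in $\operatorname{int}Q\cap\{0.3<v<0.7\}$. By (N), $s\ge t$, and the plaque of $f^{-s}B$ through that point lies in $Q$. If the point is $z_3$, then $w_s$ is at most $1+o(1)$ times the width of $Q$, so $z_1\in Q$ as well.

Thus only the components $S$ of $Q\cap f^{-s}B$, with $s\ge t$, contribute. They are strips of $Q$, and $S=Q$ for $s=t$. On a fixed plaque of $Q$, let $u_0,u_1,u_2$ be the $u$-coordinates of the three stable arcs $f^{-s}e_j$ of $S$. Put
$$l=l_S=|u_2-u_0|,\qquad G_S=\frac{u_1-u_0}{u_2-u_0}.$$
Call $S$ *thin* if $l\le C_2\varrho$, where $C_2$ is a large constant, and *thick* otherwise.

*Thin strips.* Taylor's formula gives $|\mathcal D_s[Y_I]|\lesssim x$, where $x=w_s/r\lesssim\varrho$. Also $a_s/a_t\lesssim1+n^{-1}\log(1/x)$. The factor $\mu$ vanishes at inactive times. By (A) and $\varrho\ge n^{-3}$, the thin strips contribute $O(\varrho)$ to $E_I$ in total.

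*Thick strips.* Here $l\ge n^{-3}$, so $a_s\lesssim a_t$. Up to $O(\varrho)$, the quadruple $\mathbf z$ has model coordinates
$$(u_0,v),\quad(u_1,v),\quad(u_2,v),\quad(u_1,v\pm l'),\qquad l'\asymp l.$$
The same holds for $P\mathbf z$ in the coordinates $(\hat u,\hat v)$. Hence $G(\mathbf z)$ and $G(P\mathbf z)$ equal $G_S+O(\varrho/l)$, and $k(P\mathbf z)=O(\varrho/l)$. With relative error $O(\varrho/l)$,
$$\pi_{\mathbf z}+\pi_{\Phi\mathbf z}\approx\frac{du\circ(\mathrm{Id}+L^{-1})}{u_2-u_0}=\frac{d\hat u\circ(2\,\mathrm{Id}+L+L^{-1})}{2(u_2-u_0)}\approx\frac{c_*\,d\hat u}{u_2-u_0}.$$

Subtract from $Y_I$ its affine Taylor polynomial at $(u_1,v)$. This does not change $\Delta_{P\mathbf z}Y_I$. Near the quadruple, in the coordinates $(\hat u,\hat v)$, the remainder is $O(l^2)$ and its derivative is $O(l)$. Replacing points and coefficients by their model values therefore changes $\Delta_{P\mathbf z}Y_I$ by $O(l\varrho)$. It follows that on $S$,
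$$\big(\mu(G_s,b)\mathcal D_s[Y_I]\big)\circ f^s=\mu(G_S,b\circ f^s)\,d_S\,\psi(v)+O(\varrho),\tag{7}$$
where
$$d_S=\frac{\phi(u_1)-(1-G_S)\phi(u_0)-G_S\phi(u_2)}{u_2-u_0}=O(l).$$

For large $C_2$, the error in (7) vanishes where $s$ is inactive. By (A), a point lies in $O(\log n)$ active thick strips. So these errors contribute $O(\varrho\log n)$ to $E_I$.

For $S=Q$ we have $\mu=1$ and $d_S=1+O(\varrho)$. By (5), this strip contributes $a_t|I|(c_I+O(\varrho))$ to $\mathcal L_X(Y_I)$.

It remains to treat thick strips $S\ne Q$ with $G_S\in\operatorname{supp}\chi$. For $j=1,2$, the set $S^j=S\cap f^{-s}B^j$ has area $\asymp|S|$. Its image $f^sS^j$ is a slice of $B^j$, hence an interval in the area coordinate $\sigma_j$ of $B^j$.

On $S^j$, the function $\psi(v)$ agrees up to $O(\varrho/l)$ with an affine copy of $\psi$ on that interval. Let $c(S,j)$ be the mean, over the slice, of $\theta$ times this copy. Since $d_S=O(l)$, the new error is again $O(\varrho)$. We obtain
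$$|E_I|\lesssim\varrho\log n+\sum_{S,j}l_S\frac{|S|}{|Q|}|c(S,j)|.\tag{8}$$

*Summing over $I$.* All these strips have $l_S\lesssim\kappa$. So (A) gives $\sum_Sl_S|S|\lesssim\kappa|Q|$.

Fix $j$ and $k$. The intervals arising from all pairs $(I,S)$ with $l_S\asymp2^{-k}$ form a packed family. Indeed, fix $y\in B^j$ and the approximate length $2^{-k}r^2$ of an interval containing $\sigma_j(y)$. This determines $r$ and $w_s(y)\asymp2^{-k}r$ up to constants, and hence $s$ up to $O(1)$. The point $f^{-s}y$ lies in $O(1)$ squares $Q_I$ of diameter $\asymp r$.

Lemma 1 now gives $\sum_{l_S\asymp2^{-k}}|S|\,c(S,j)^2\lesssim|B|$. Apply Cauchy–Schwarz to (8), and use (2) on dyadic blocks of $n$:
$$\sum_IE_I^2|I|\lesssim o(1)+\kappa\sum_{2^{-k}\lesssim\kappa}2^{-k}|B|.$$
This proves (6).

### Step 3: selecting bumps

Put $\zeta=(\alpha-\gamma)/2$. For a power of two $N\gtrsim t_0$, consider the $I\in\mathcal I$ with $N\le n(Q_I)<2N$. Put $x_I=c_IN^\alpha/a_{t(I)}$, so that $|x_I|\asymp|c_I|$.

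Start with $Z_{N-1}=0$ and proceed through $n=N,\dots,2N-1$. Keep an interval $I$ with $n(Q_I)=n$ if $|Z_{n-1}|\le N^\zeta$ somewhere on $P(Q_I)$, and discard it otherwise. Set
$$Z_n=Z_{n-1}+\sum_{I\text{ kept},\ n(Q_I)=n}x_I\,DY_I .$$
By packing, each increment is $O(1)$ and $Z_{n-1}$ has Lipschitz constant $O(2^n)$. Induction gives $\|Z_n\|_\infty\le N^\zeta+O(1)$.

*The discarded squares cover little area.* Lemma 1 applies to the functions $DY_I$, for any range of levels $n$. Split each partial sum into $O(\log N)$ dyadic ranges, as in the Rademacher–Menshov inequality. This gives $\|\max_n|Z_n|\|_2\lesssim\log N$. So the union of the discarded squares has area $\lesssim N^{-2\zeta}\log^2N$.

*They also carry little of the sum.* Let $g_I=\psi(v)1_{[0,1]}(u)$, and put $\tilde c_I=|I|^{-1}\langle\theta\circ f^{t(I)},g_I\rangle$. By (5), $\tilde c_I=c_I+O(\varrho(Q_I))$.

Expand $\theta\circ f^{t(I)}$ into $\theta$ and at most $T$ increments of size $1/M$. Apply Lemma 1 to each of these functions, restricted to a fixed dilate of a ball $U$. Minkowski's inequality gives
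$$\sum_{Q_I\subset U}\tilde c_I^2|I|\lesssim(1+T/M)^2|U|.$$
Now use (1) and (2), and sum over $N$:
$$\sum_{I\text{ discarded}}c_I^2|I|=o(1).\tag{9}$$

*The sum of the kept bumps is admissible.* Put $Y=\sum_{I\text{ kept}}c_IY_I/a_{t(I)}$. Its part $Y^N$ from block $N$ satisfies
$$\|Y^N\|_{C^1}\lesssim N^{\zeta-\alpha}=N^{-\gamma-\zeta},\qquad\|D^2Y^N\|_\infty\lesssim4^N.$$
At distance $2^{-k}$, use the first bound for $N\ge k/4$ and the second for $N<k/4$. This shows that $DY$ has modulus $O(t_0^{-\zeta})\,\omega_\gamma$. Hence $Y\in\mathcal K$ for large $t_0$.

Finally, $\mathcal L_X(Y)=\sum_{\text{kept}}c_I(c_I+E_I)|I|$. The proposition follows from (6), (9) and Cauchy–Schwarz. ∎

## 7. End of the proof of Theorem A

We use the following case of Ky Fan's inequality [F]. Let $\mathcal K$ be a compact convex subset of a Banach space. Suppose $F(X,Y)$ is continuous in $X$, affine in $Y$, and zero on the diagonal. Then some $X$ satisfies $F(X,Y)\le0$ for all $Y$.

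Apply this to $F(X,Y)=\mathcal L_X(Y)-\mathcal L_X(X)$. For each $m$ we obtain $X_m\in\mathcal K$ with $\max_Y\mathcal L_{X_m}(Y)=\mathcal L_{X_m}(X_m)$. By Propositions 7 and 8, we can fix $t_0$ so that for all large $m$, the function $\theta_m=\theta_{X_m,m}$ satisfies
$$\sum_{I\in\mathcal I}c_I^2|I|\lesssim\kappa|B_m|.\tag{10}$$
Here $B_m$ is the box of $f_{X_m}$. We also take $t_0$ so large that $\Lambda^{-3t_0}<A_0/100$.

Pass to a subsequence along which $X_m\to X$ in $C^1$ and $\theta_m\to\theta_\infty$ weakly in $L^2$. Put $f=f_X$, with box $B$. The maps preserve area and converge uniformly, and $\|\theta_m\circ f_{X_m}-\theta_m\|_\infty\to0$. Testing against continuous functions gives $\theta_\infty\circ f=\theta_\infty$.

Suppose $f$ is ergodic. Then $\theta_\infty=\frac12$. The boxes and their area coordinates converge, so $\bar\theta_m\to\frac12 1_{[0,|B|]}$ weakly.

Let $\mathcal G_m$ be the set of good values at distance more than $2\Lambda^{-3t_0}$ from the ends of $[0,|B_m|]$. By Lemma 4, $|\mathcal G_m|\ge|B_m|/2$. On $\mathcal G_m$, split the wavelet expansion of $\bar\theta_m$ into three parts.

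- **The part with $|I|>\Lambda^{-3t_0}$.** This projection has finite rank on functions supported in a fixed bounded interval. So it converges in norm to the projection of $\frac121_{[0,|B|]}$, which equals $\frac12$ on $\mathcal G_m$ for large $m$.

- **The part with $\Lambda^{-7m}\le|I|\le\Lambda^{-3t_0}$.** Only intervals in $\mathcal I$ meet $\mathcal G_m$. By (10), this part has squared norm $O(\kappa|B_m|)$ there.

- **The part with $|I|<\Lambda^{-7m}$.** By Lemma 5, $\bar\theta_m$ is uniformly within $O(m^2\lambda^{-m})$ of the restriction of $\theta_m$ to $e_1$. A slice of small area $x$ is a forward iterate of a square, so its stable arcs have length $O(\sqrt x)$. The restriction therefore has coefficients $O(m^2\Lambda^{3m}|I|^{1/2})$. So the norm of this part tends to $0$.

Consequently
$$\limsup_m\int_{\mathcal G_m}(\bar\theta_m-\tfrac12)^2\le C\kappa|B|,$$
with $C$ independent of $\kappa$.

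On the other hand, $(\bar\theta_m-\frac12)^2=\frac14-\bar\theta_m(1-\bar\theta_m)$, and $\theta_m$ is nearly constant on plaques. By Lemma 5, the same integrals have lower limit at least
$$\tfrac18|B|-\kappa A_0\ge(\tfrac18-2\kappa)|B|.$$
For small $\kappa$ the two bounds are incompatible. Hence $f$ is not ergodic. Since $\varepsilon$ can be arbitrarily small, Theorem A follows. ∎
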